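\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\lb}{\mathit{lb}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\List}{\operatorname{List}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Hh}{\mathcal{H}}

\begin{document}

\title{Batching with many speeds and the hardness of approximating\\ flow shop scheduling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the approximability of \emph{flow shop} scheduling, in which every job visits all machines in the same order. Let $\lb$ be the larger of the maximum job length and the maximum machine load. We show that it is NP-hard to approximate the minimum makespan within a factor of $\Omega(\log \lb/(\log\log \lb)^2)$. Every instance has a schedule of length $O(\lb\log \lb\log\log \lb)$, so this gap is optimal up to a power of $\log\log \lb$. In terms of the number $N$ of operations we obtain hardness $\Omega(\sqrt{\log N}/(\log\log N)^2)$, assuming $NP\not\subseteq DTIME(n^{O(\log\log n)})$. Both bounds also hold for the sum of completion times. Mastrolilli and Svensson [JACM 2011] proved nearly logarithmic hardness when jobs are allowed to skip machines, and left the flow shop problem itself open. Our main tool is a small flow shop that behaves like a batch processor. It can serve many jobs quickly only if they belong to a few classes, and this lets us encode the labels of a Label Cover instance by the times at which jobs move.
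\end{abstract}

\section{Introduction}

This paper is about the flow shop problem, one of the oldest problems in scheduling. Johnson solved the case of two machines in 1954~\cite{J54}, and the case of three machines is strongly NP-hard~\cite{GJS76}. When the number of machines is part of the input, the known algorithms lose a factor that is at least logarithmic, while the best published lower bound that we are aware of is $5/4$~\cite{W97}. Closing this gap is on the list of ten open problems of Schuurman and Woeginger~\cite{SW99}. We show that the logarithmic loss is necessary.

\subsection{The flow shop problem}

An instance has a list of machines $M_1,\dots,M_m$ and a set of jobs. Each job has one \emph{operation} on each machine, and the length of an operation is a nonnegative integer. A schedule assigns a start time to every operation, subject to two rules:
\begin{enumerate}
\item The operation of a job on $M_{i+1}$ starts no earlier than its operation on $M_i$ ends.
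\item Of any two operations on the same machine, one ends no later than the other starts.
\end{enumerate}
Operations cannot be interrupted, but jobs may overtake each other. As in~\cite{MS11}, the second rule applies to operations of length zero too: a job cannot pass a machine that is in the middle of another operation. The \emph{makespan} is the time at which the last job is completed. The problem of minimizing it is usually written $F||C_{\max}$.

The \emph{length} of a job and the \emph{load} of a machine are the total lengths of their operations. The largest of all job lengths and machine loads is denoted by $\lb$, and is a lower bound on the makespan. We write $N$ for the number of operations. Logarithms are to base $2$, and $[n]=\{1,\dots,n\}$.

Two more general problems will come up. In a \emph{generalized flow shop} (or flow shop with jumps) a job may omit machines altogether. In an \emph{acyclic job shop} each job visits some of the machines, each at most once, in an order of its own.

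\subsection{Previous work}

For a fixed number of machines, flow shop has an approximation scheme~\cite{H98}. For an unbounded number, the known upper bounds come from job shop scheduling. Leighton, Maggs and Rao~\cite{LMR94} showed that acyclic job shops with unit lengths have schedules of length $O(\lb)$. Shmoys, Stein and Wein~\cite{SSW94} gave a polylogarithmic approximation for arbitrary lengths, which was improved in~\cite{GPSS01}. Feige and Scheideler~\cite{FS02} proved that acyclic job shops have schedules of length $O(\lb\log\lb\log\log\lb)$, and that this is nearly tight. Czumaj and Scheideler~\cite{CS00} gave an algorithmic version.

The work closest to ours is by Mastrolilli and Svensson~\cite{MS11}. They constructed flow shops whose optimum is $\Omega(\lb\log\lb/\log\log\lb)$. They also proved that \emph{generalized} flow shop has no constant approximation unless $P=NP$, and no $(\log\lb)^{1-\epsilon}$-approximation unless $NP$ has randomized quasi-polynomial time algorithms. They left open whether such hardness holds for flow shop itself.

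\subsection{Our results}

Our main result answers this question, and needs only the assumption that $P\neq NP$.

\begin{theorem}\label{thm:lb}
There is a constant $c>0$ such that, for every sufficiently large constant $\ell$, it is NP-hard to approximate the minimum makespan of flow shop instances with $\lb\le\ell$ within a factor of $c\log\ell/(\log\log\ell)^2$.
\end{theorem}

In particular, unless $P=NP$, no polynomial time algorithm has ratio $O((\log\lb)^{1-\epsilon})$ for any $\epsilon>0$. The same reduction gives a bound in terms of the size of the instance.

\begin{theorem}\label{thm:size}
There is a constant $c>0$ such that, unless $NP\subseteq DTIME(n^{O(\log\log n)})$, no polynomial time algorithm approximates the minimum makespan of a flow shop within a factor of $c\sqrt{\log N}/(\log\log N)^2$. This remains true if all operations must have positive length.
\end{theorem}

Both theorems hold for the sum of completion times as well.

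Theorem~\ref{thm:lb} is essentially tight. Our instances have many operations of length zero, so in Section~\ref{sec:upper} we check that these do not affect the upper bound of~\cite{FS02}: the optimum always lies between $\lb$ and $O(\lb\log\lb\log\log\lb)$. The gap in Theorem~\ref{thm:lb} therefore cannot be enlarged by more than a factor of $O((\log\log\ell)^3)$. We do not know whether the exponent $1/2$ in Theorem~\ref{thm:size} is tight.

\subsection{The obstacle in \cite{MS11}}

The instances of~\cite{FS02,MS11} contain jobs of many \emph{frequencies}. A job of high frequency has many short operations, and between them it must pass machines that run long operations. Jobs of different frequencies therefore cannot all make progress at once.

To turn this into a hardness result, Mastrolilli and Svensson start from graph coloring and let two groups of jobs share machines only if the corresponding vertices are adjacent. A color class can then run without any interference. This depends on the ability to omit machines. In a flow shop every job has to pass every machine, so the jobs of nonadjacent vertices obstruct each other as well, and the short schedule for a colorable graph is lost.

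\subsection{Some remarks on our techniques}

We do not try to keep different frequencies apart in space. Instead we build a gadget, called a \emph{station}, in which all $q$ frequencies obstruct each other. We think of the frequency of a job at a station as its \emph{class}. A job has different classes at different stations.

The new ingredient is that each class comes in $\mu$ different \emph{speeds}. Jobs of one class have operations of equal length, so they do not obstruct each other whatever their speeds are. A station can thus serve a full batch of one class, at all $\mu$ speeds simultaneously, in constant time. One might hope to do as well by serving many small batches of different classes. The speeds prevent this, because a small batch falls apart as it moves unless the fast jobs wait for the slow ones. Our packing lemma makes this precise. It says that thinly spread traffic gains nothing from the $\mu$ speeds, so that in a short time window only a few classes can be served efficiently. Its proof uses the idea of~\cite{FS02,MS11} that a job which is not delayed for long rarely overlaps the operations of lower frequency.

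We then take a Label Cover instance in which, in the completeness case, every label is used equally often by a family of perfect labelings. Such instances were used in~\cite{FHKS02}. A job represents an edge with a consistent pair of labels. It visits stations belonging to the two endpoints, and its classes there are hash values of the labels. If the perfect labelings exist, they can be sent through the shop one after another. Conversely, in a short schedule many jobs visit both endpoints in the same time window. The classes served in that window give short lists of labels that satisfy many edges.

For $\lb$ to be independent of the size of the input, each machine may receive only a bounded number of jobs. So the construction must be sparsified without losing soundness. This is often done by random sampling (see e.g.~\cite{DKR12}). We use walks on an expander~\cite{AKS87}, which keeps the reduction deterministic.

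\section{Packing lemma for stations}\label{sec:station}

Fix positive integers $q,\mu,r$, where $r$ is a multiple of $4\mu$. Let $L=q\mu$ and $B=r^L$. It is convenient to work with lengths that are integer multiples of $r^{-q}$. We will scale them to integers at the end.

There are $L$ \emph{types}. Type $x\in[L]$ has \emph{class} $c(x)=\lceil x/\mu\rceil\in[q]$, and we let
\[
T_x=r^{-c(x)},\qquad \rho_x=r^{x-L},\qquad s_x=\rho_xT_x .
\]
To build a \emph{layer} of type $x$, cut the interval $[0,1)$ into half-open \emph{cells} of length $s_x$, and place a machine at the midpoint of each cell. Also cut $[0,1)$ into \emph{tracks} of length $\rho_x$. A track $K$ of this layer contains $\capa(K)=1/T_x$ of the layer's machines, and we call this number its \emph{capacity}.

A \emph{station} consists of $Bs_x=r^{x-c(x)}$ layers of type $x$, for every $x\in[L]$. Tracks in different layers are regarded as different, so the station has $B$ machines and $BT_x$ tracks of type $x$. All the machines are ordered by their positions in $[0,1)$, with ties broken arbitrarily. Since all cell and track lengths are powers of $r$, any two of these intervals are nested or disjoint.

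A job that is \emph{assigned} to a track of type $x$ has an operation of length $T_x$ on each machine of that track, and an operation of length zero on every other machine of the station. Its total length in the station is $1$, so $\rho_x$ can be thought of as its speed. We say that a job \emph{crosses} the station within a time interval $I$ if all its operations in the station, including those of length zero, take place in $I$.

We first observe that a single class can be served quickly.

\begin{lemma}\label{lem:batch}
Suppose that some jobs are assigned to tracks of one class, with at most $\capa(K)$ jobs on each track $K$. Then they can all cross the station within the interval $[0,2]$.
\end{lemma}
\begin{proof}
All operations of positive length have the same length $T$. On each track, number the jobs and the machines starting from $0$, and let job $i$ start on machine $l$ at time $(i+l)T$. Since $i,l<1/T$, everything ends before time $2$. A job performs each operation of length zero at the start of its next positive operation, or at the end of its last one if there is no next one. These times are multiples of $T$, when no machine is in the middle of an operation.
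\end{proof}

We now turn to arbitrary schedules. For the next two lemmas, fix a schedule, a time interval $I$ of length $W$, and one layer of each type. Let $\J$ be a set of jobs that are assigned to tracks of these layers and cross the station within $I$. Assume that each track $K$ holds at most $\capa(K)/(4\mu)$ jobs of $\J$.

With each positive operation of a job in $\J$ we associate an open rectangle in $[0,1]\times I$. Its first side is the cell of the machine, and its second side is the middle third of the time interval of the operation. Rectangles of the same type are disjoint, because they belong either to different cells or to different operations on one machine.

Let $R(j)$ be the union of the rectangles of job $j$, and let $R_x$ be the union of all rectangles of type $x$. If $j$ has type $y$, then $R(j)$ has height $T_y/3$ over almost every point of its track, and so
\begin{equation}\label{eq:area}
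\area R(j)=\rho_yT_y/3=s_y/3 .
\end{equation}
We will show that rectangles of different types overlap very little. We begin with types of different classes.

\begin{lemma}\label{lem:different}
If $j\in\J$ has type $y$ and $c(x)<c(y)$, then $\area(R(j)\cap R_x)\le \frac{3W}{r}\area R(j)$.
\end{lemma}
\begin{proof}
Let $s=\max\{s_x,s_y\}$, and cut the track of $j$ into intervals of length $s$, which we call blocks. A block is \emph{hit} if $R(j)$ and $R_x$ meet above it.

Consider a block that is hit. It contains a machine $M$ of type $x$ that runs an operation during some interval $[a,a+T_x]$. It also contains a machine on which $j$ is being processed at some time in $(a+T_x/3,\,a+2T_x/3)$. Job $j$ has an operation of length zero on $M$, which takes place no later than $a$ or no earlier than $a+T_x$. In either case, $j$ spends at least $T_x/3$ time between the start of its first operation in the block and the end of its last one.

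The machines in a block are consecutive in the machine order. So these periods have disjoint interiors for different blocks, and they all lie in $I$. Thus at most $3W/T_x$ blocks are hit. The fraction of the track that they cover is at most
\[
\frac{3W}{T_x}\cdot\frac{s}{\rho_y}=3W\max\left\{\frac{\rho_x}{\rho_y},\frac{T_y}{T_x}\right\}\le\frac{3W}{r}.
\]
Since $R(j)$ has constant height, the lemma follows.
\end{proof}

Jobs of the same class do not obstruct each other, so for them we need a different argument. The point is that a fast job can meet a slow job a second time only if it has waited.

\begin{lemma}\label{lem:same}
If $j\in\J$ has type $y$, and $x<y$ satisfies $c(x)=c(y)$, then
\[
\area(R(j)\cap R_x)\le\left(\frac1{4\mu}+\frac{3W}{r}\right)\area R(j).
\]
\end{lemma}
\begin{proof}
Let $T=T_x=T_y$. Let $C_1,C_2,\dots$ be the cells of type $y$ on the track of $j$, and let $t_b$ be the start time of the positive operation of $j$ in $C_b$. Note that $t_b-t_{b-1}\ge T$. Each $C_b$ is a union of cells of type $x$. Let $m_b$ be the first machine in $C_b$ of the chosen layer of type $x$.

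A \emph{meeting} is a pair $(i,b)$, where $i\in\J$ has type $x$ and some rectangle of $i$ intersects the rectangle of $j$ above $C_b$. The rectangles of $i$ are at least $2T/3$ apart in time, and the rectangle of $j$ has height $T/3$. So a meeting involves only one rectangle of $i$, and contributes at most $s_xT/3$ to the area of $R(j)\cap R_x$. By \eqref{eq:area}, this is a $T\rho_x/\rho_y$ fraction of the area of $R(j)$. It remains to count the meetings.

The track of $j$ lies over $\rho_y/\rho_x$ tracks of type $x$, and each of them holds at most $1/(4\mu T)$ jobs of $\J$. So the first meetings of all jobs $i$ together account for at most a $1/(4\mu)$ fraction of the area.

Now let $(i,a)$ and $(i,a')$, with $a<a'$, be two consecutive meetings of the same job. For every $b$ with $a<b\le a'$, the machine $m_b$ is on the track of $i$. Let $z_b$ be the time at which $i$ starts on it. The first meeting shows that $z_{a+1}>t_a$, and the second shows that $z_{a'}<t_{a'}+T$. Take the smallest $b$ in $(a,a']$ with $z_b<t_b+T$. Then $z_b>t_{b-1}$. Indeed, we have just seen this if $b=a+1$, and otherwise $z_b>z_{b-1}\ge t_{b-1}+T$. We charge the meeting $(i,a')$ to the operation of $i$ on $m_b$, which starts in the interval $(t_{b-1},t_b+T)$.

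No operation is charged twice, since the ranges $(a,a']$ for a fixed job $i$ are disjoint. The number of positive operations that start on $m_b$ in $(t_{b-1},t_b+T)$ is at most
\[
\frac{t_b-t_{b-1}}{T}+2\le\frac{3(t_b-t_{b-1})}{T}.
\]
Summing over $b$, there are at most $3W/T$ meetings other than the first ones. They account for at most a $3W\rho_x/\rho_y\le 3W/r$ fraction of the area.
\end{proof}

We can now prove the packing lemma. It should be compared with Lemma~\ref{lem:batch}, in which $\mu B$ jobs cross the station in time $2$.

\begin{lemma}\label{lem:packing}
Suppose that $r\ge 12WL$. Fix a schedule and a time interval $I$ of length $W$. For each track $K$ of a station, let $n_K$ be at most the number of jobs that are assigned to $K$ and cross the station within $I$. Then
\[
\sum_K\min\left\{n_K,\frac{\capa(K)}{4\mu}\right\}\le 6WB .
\]
\end{lemma}
\begin{proof}
We may take the $n_K$ to be integers, and $\capa(K)/(4\mu)$ is an integer since $4\mu$ divides $r$. Select $\min\{n_K,\capa(K)/(4\mu)\}$ of these jobs from each track $K$. Choose one layer of each type uniformly at random, and let $\J$ consist of the selected jobs in the chosen layers.

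Let $j\in\J$ have type $y$. Fewer than $\mu$ smaller types have the same class as $y$. So by Lemmas~\ref{lem:different} and~\ref{lem:same}, the fraction of $R(j)$ that is covered by $\bigcup_{x<y}R_x$ is at most $\mu\cdot\frac1{4\mu}+L\cdot\frac{3W}{r}\le\frac12$. The uncovered parts of the sets $R(j)$ are pairwise disjoint, and they lie in $[0,1]\times I$. Hence $\sum_{j\in\J}\area R(j)\le 2W$.

A selected job of type $y$ belongs to $\J$ with probability $1/(Bs_y)$, and then its area is $s_y/3$. Taking expectations, the number of selected jobs divided by $3B$ is at most $2W$.
\end{proof}

\section{Label Cover with many solutions}

A Label Cover instance consists of a bipartite graph $(U,V,E)$, label sets $\Sigma_U$ and $\Sigma_V$, and a map $\pi_e:\Sigma_U\to\Sigma_V$ for each edge $e$. A labeling $\sigma$ \emph{satisfies} $e=(u,v)$ if $\pi_e(\sigma(u))=\sigma(v)$. We need instances that have many perfect labelings in the completeness case. These come from the following result of Feige, Halld\'orsson, Kortsarz and Srinivasan~\cite{FHKS02}. For some $\epsilon_0>0$, it is NP-hard to distinguish $5$-regular graphs that are $3$-colorable from those in which every $3$-coloring leaves at least an $\epsilon_0$ fraction of the edges monochromatic.

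\begin{lemma}\label{lem:LC}
There is a constant $\gamma>0$ with the following property. Given an integer $t\ge 1$ and a 3SAT formula of size $n$, we can construct in time $n^{O(t)}$ a Label Cover instance in which $|U|=|V|$, every vertex has degree $10^t$, $|\Sigma_U|=Q:=6^t$ and $|\Sigma_V|=3^t$, such that:
\begin{enumerate}
\item If the formula is satisfiable, there are labelings $\sigma_1,\dots,\sigma_Q$ that satisfy all edges, and for each $u\in U$ and $a\in\Sigma_U$ there is exactly one $g$ with $\sigma_g(u)=a$.
\item Otherwise, no labeling satisfies more than a $2^{-\gamma t}$ fraction of the edges.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F$ be the $5$-regular graph given by the result above. As in~\cite{DKR12}, we make the instance regular by duplication before applying parallel repetition. Put two copies of each edge of $F$ on the left and five copies of each vertex on the right. Join every copy of an edge to every copy of each of its endpoints. This graph is $10$-regular. A left label is a pair of distinct colors for the two endpoints, a right label is a color, and the constraints check agreement.

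Suppose that the formula is unsatisfiable. Fix a labeling, one of the two left copies of $F$, and one of the five right copies. The right labels form a coloring of $F$, and each monochromatic edge violates at least one of its two constraints. So at least an $\epsilon_0/2$ fraction of the constraints are violated. We take the $t$-fold parallel repetition of this instance. By the theorem of Raz~\cite{R98}, its value is at most $2^{-\gamma t}$ for some $\gamma>0$ that depends only on $\epsilon_0$.

If the formula is satisfiable, fix a proper coloring of $F$, and apply a separate permutation of the three colors in each of the $t$ coordinates. This gives $6^t$ labelings that satisfy all edges. Each ordered pair of distinct colors is mapped to each such pair by exactly one permutation, which proves the first item.
\end{proof}

There are many more labels than classes, so we will hash the labels. Let $q$ be a prime, and identify $\F_q$ with the set of classes $[q]$. Let $p$ be the least integer with $q^p\ge Q$, and identify $\Sigma_U$ and $\Sigma_V$ with subsets of $\F_q^p$. Let $\Hh$ be the set of all linear maps $\F_q^p\to\F_q$. Then $|\Hh|\le qQ$, and two distinct labels collide under a uniformly random $h\in\Hh$ with probability $1/q$. The next lemma is a form of the Johnson bound.

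\begin{lemma}\label{lem:hash}
For each $h\in\Hh$, let $f_h:\F_q\to[0,1]$ satisfy $\sum_c f_h(c)\le q/32$. Then fewer than $q$ elements $a\in\F_q^p$ have $\E_h[f_h(h(a))]>1/4$.
\end{lemma}
\begin{proof}
Let $A$ be any set of $q$ elements, and let $n_h(c)$ be the number of $a\in A$ with $h(a)=c$. Counting collisions gives $\E_h\sum_c n_h(c)^2=q+q(q-1)/q\le 2q$. Also $\sum_c f_h(c)^2\le q/32$ for each $h$. By the Cauchy--Schwarz inequality,
\[
\sum_{a\in A}\E_h[f_h(h(a))]=\E_h\sum_c f_h(c)\,n_h(c)\le\sqrt{\frac q{32}\cdot 2q}=\frac q4 .
\]
So it is impossible for all $q$ terms on the left to exceed $1/4$.
\end{proof}

Finally, we recall the hitting property of expander walks~\cite{AKS87}.

\begin{lemma}\label{lem:walk}
There is a constant $d$ such that, given a finite set $\Omega$, we can construct in time polynomial in $|\Omega|$ a $d$-regular multigraph on $\Omega$ with the following property. If each of $X_1,\dots,X_k\subseteq\Omega$ has size at most $|\Omega|/4$, then a uniformly random walk $(\omega_1,\dots,\omega_k)$ satisfies $\omega_i\in X_i$ for all $i$ with probability at most $2^{-(k-1)}$.
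\end{lemma}
\begin{proof}
Explicit constant degree expanders exist on any number of vertices (see~\cite[Chapter 21]{AB09}). By taking a constant power, we may assume that the nontrivial eigenvalues of the normalized adjacency matrix $A$ have absolute value at most $1/4$. Let $P_i$ be the projection onto the coordinates in $X_i$. Since $A$ is the averaging operator plus a matrix of norm at most $1/4$, we have $\|P_iAP_{i+1}\|\le 1/4+1/4$. For $k\ge2$, the probability in question is $\mathbf 1^T(P_1AP_2)\cdots(P_{k-1}AP_k)\mathbf 1/|\Omega|\le 2^{-(k-1)}$.
\end{proof}

\section{Hardness of flow shop}

We now reduce Label Cover to flow shop. Let $q$ be a sufficiently large prime. We apply Lemma~\ref{lem:LC} with $t=\lceil 7\gamma^{-1}\log q\rceil$, so that the soundness is at most $q^{-7}$. With $Q=6^t$, and $d$ as in Lemma~\ref{lem:walk}, we set
\begin{align*}
k&=\lceil\log Q\rceil+6, & \mu&=kq, & \Lambda&=10^td^{k-1}, & r&=4q\mu L\Lambda,\\
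S&=2kQ, & W&=q/768, & G&=W/(8k).
\end{align*}
Here $L=q\mu$ and $B=r^L$, as in Section~\ref{sec:station}. Note that $t$ and $k$ are $\Theta(\log q)$, that $Q$, $\Lambda$ and $r$ are $q^{O(1)}$, and that $G=\Theta(q/\log q)$. Also $r\ge12WL$, and both $4\mu$ and $\Lambda$ divide $r$.

The machines are arranged in $Q$ identical \emph{rounds}. Each round has $2k$ \emph{stages}, for a total of $S$ stages. For $i\in[k]$, stage $i$ of a round has a station for each pair $(u,h)\in U\times\Hh$, and stage $k+i$ has a station for each pair $(v,h)\in V\times\Hh$. We order the machines first by round, then by stage, then by station (in any order), and then by the order inside the station.

To assign jobs to tracks, let
\[
\Omega=\Hh\times[\mu]\times[B/\Lambda].
\]
Given $\omega=(h,s,z)\in\Omega$ and a label $a$, we define a track $K(\omega,a)$ as follows. Its class is $c=h(a)$ and its type is $(c-1)\mu+s$. A station has $B/r^c$ tracks of this type. We divide $[B/\Lambda]$ into $B/r^c$ blocks of $r^c/\Lambda$ consecutive integers, one block for each of these tracks, and take the track whose block contains $z$.

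Put the expander of Lemma~\ref{lem:walk} on $\Omega$. There is one job for each choice of
\begin{itemize}
\item an edge $e=(u,v)\in E$,
\item a label $a\in\Sigma_U$, and
\item a walk $(\omega_1,\dots,\omega_k)$ in the expander, with parallel edges counted separately.
\end{itemize}
Let $h_i$ be the first component of $\omega_i$. In stage $i$ of every round, the job is assigned to the track $K(\omega_i,a)$ of the station $(u,h_i)$. In stage $k+i$, it is assigned to the track $K(\omega_i,\pi_e(a))$ of the station $(v,h_i)$. All its operations in the other stations have length zero.

The number of jobs is
\begin{equation}\label{eq:jobs}
J=|U|\cdot10^t\cdot Q\cdot|\Omega|\,d^{k-1}=|U|\,Q\,|\Hh|\,\mu B .
\end{equation}
Exactly $d^{k-1}$ walks have any given $i$th vertex. So a fixed pair $(e,a)$ sends to a track $K$ of class $c$ at most
\begin{equation}\label{eq:load}
d^{k-1}\cdot r^c/\Lambda=\capa(K)/10^t
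\end{equation}
jobs. Only the $10^t$ edges at one vertex send jobs to a given station. Thus a track receives at most $Q\capa(K)$ jobs, and every machine has load at most $Q$. Every job has length $S$. After multiplying all lengths by $r^q$, we get an instance with integer lengths and
\begin{equation}\label{eq:lb}
\lb=Sr^q=2^{\Theta(q\log q)} .
\end{equation}
The next two lemmas are stated for the lengths before scaling. We first prove the easy direction.

\begin{lemma}\label{lem:yes}
If the formula is satisfiable, then there is a schedule of makespan at most $3S$.
\end{lemma}
\begin{proof}
Let $\sigma_1,\dots,\sigma_Q$ be the labelings from Lemma~\ref{lem:LC}. Let group $g$ consist of the jobs whose edge $(u,v)$ and label $a$ satisfy $a=\sigma_g(u)$. Every job is in exactly one group.

Since $\sigma_g$ satisfies all edges, every job of group $g$ that is assigned to a station $(w,h)$, with $w\in U\cup V$, has class $h(\sigma_g(w))$ there. The group uses one label for each edge, so by \eqref{eq:load} it sends at most $\capa(K)$ jobs to each track $K$. Hence Lemma~\ref{lem:batch} applies to each group at each station.

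Number the stages of all rounds consecutively from $1$ to $S$. We process group $g$ in stage $l$ during the interval $[2(g+l-2),\,2(g+l-1)]$, using Lemma~\ref{lem:batch} in every station of the stage. A job passes the stations of the stage that precede its own at the beginning of this interval, and those that follow its own at the end. This is allowed, since no machine is in the middle of an operation at an even integer time. Different groups use a stage during different intervals, so the schedule is feasible. Its makespan is at most $2(Q+S)\le3S$.
\end{proof}

For the other direction, we decode lists of labels from a single time window.

\begin{lemma}\label{lem:no}
If the formula is unsatisfiable, then in every schedule fewer than half of the jobs are completed by time $GS$.
\end{lemma}
\begin{proof}
Suppose that at least $J/2$ jobs are completed by time $GS=QW/4$. The \emph{period} of a job in a round is the interval from the start of its first operation in that round to the end of its last one. The $Q$ periods of a job have disjoint interiors. So there is a round in which the periods of these jobs have average length at most $W/4$, and then at least $J/4$ of them have a period of length at most $W/2$. We fix this round.

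Each of these short periods is contained in one of the windows $[lW/2,\,lW/2+W]$ with $l\in\{0,1,\dots,Q/2\}$. There are at most $Q$ such windows. Hence some window $I$ contains the periods of a set $\J$ of jobs with
\begin{equation}\label{eq:many}
|\J|\ge\frac{J}{4Q}.
\end{equation}
Every job of $\J$ crosses every station of the round within $I$.

Call a track $K$ of this round \emph{heavy} if at least $\capa(K)/(4\mu)$ jobs of $\J$ are assigned to it, and \emph{light} otherwise. By Lemma~\ref{lem:packing}, the following two facts hold in each station:
\begin{enumerate}
\item[(a)] At most $6WB$ jobs of $\J$ are assigned to light tracks.
\item[(b)] The total capacity of the heavy tracks is at most $24\mu WB$.
\end{enumerate}
The round has $2k|U||\Hh|$ stations. So by (a) and \eqref{eq:jobs}, the number of jobs of $\J$ that use any light track is at most
\begin{equation}\label{eq:light}
12kW|U||\Hh|B=\frac{12kW}{\mu}\cdot\frac JQ=\frac{J}{64Q}.
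\end{equation}

We now use (b) to define the lists. Fix a stage of the round and a vertex $w$ that has stations in it. For $h\in\Hh$ and a class $c$, let $f_h(c)$ be the total capacity of the heavy tracks of class $c$ in the station $(w,h)$, divided by $\mu B$. Then $f_h(c)\in[0,1]$, and (b) gives $\sum_cf_h(c)\le24W=q/32$.

A track of capacity $r^c$ corresponds to $r^c/\Lambda$ of the $\mu B/\Lambda$ pairs $(s,z)$. So for a label $a$, the fraction of $\omega=(h,s,z)\in\Omega$ for which $K(\omega,a)$ is heavy in the station $(w,h)$ is exactly $\E_h[f_h(h(a))]$. Call $a$ \emph{popular} for $w$ in this stage if this fraction is more than $1/4$. By Lemma~\ref{lem:hash}, fewer than $q$ labels are popular. Let $\List(w)$ be the set of labels that are popular for $w$ in at least one of its $k$ stages. Then $|\List(w)|\le kq$.

Say that a pair $(e,a)$ with $e=(u,v)$ is \emph{listed} if $a\in\List(u)$ and $\pi_e(a)\in\List(v)$. Give each vertex a uniformly random label from its list, or an arbitrary label if the list is empty. An edge that occurs in a listed pair is then satisfied with probability at least $1/(kq)^2$. So at most a $(kq)^2q^{-7}$ fraction of the edges occur in listed pairs, and each of them occurs in at most $kq$ listed pairs. Every pair has the same number of jobs. For large $q$, the number of jobs that belong to listed pairs is therefore at most
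\begin{equation}\label{eq:listed}
(kq)^3q^{-7}\cdot\frac JQ\le\frac{J}{32Q}.
\end{equation}

Finally, consider a pair $(e,a)$ that is not listed. Suppose that $a\notin\List(u)$; the case $\pi_e(a)\notin\List(v)$ is the same. For $i\in[k]$, let $X_i$ be the set of $\omega=(h,s,z)$ such that $K(\omega,a)$ is heavy in the station $(u,h)$ of stage $i$. Since $a$ is not popular for $u$ in any stage, $|X_i|\le|\Omega|/4$. A job of this pair uses only heavy tracks only if its walk has $\omega_i\in X_i$ for all $i$. By Lemma~\ref{lem:walk}, this happens for at most a $2^{-(k-1)}\le1/(32Q)$ fraction of the jobs of the pair.

Adding this to \eqref{eq:light} and \eqref{eq:listed} gives
\[
|\J|\le\left(\frac1{64}+\frac1{32}+\frac1{32}\right)\frac JQ<\frac J{4Q},
\]
which contradicts \eqref{eq:many}.
\end{proof}

Lemmas~\ref{lem:yes} and~\ref{lem:no} give a gap of $G/3$ for the makespan. They give a gap of $G/6$ for the sum of completion times, since this sum is at most $3SJ$ in the first case and at least $GSJ/2$ in the second. Both gaps are $\Theta(q/\log q)$. The numbers of jobs and machines are each $|U|\cdot B\cdot q^{O(1)}$, so
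\begin{equation}\label{eq:size}
\Omega(q^2\log^2q)\le\log N\le O(\log q\log n+q^2\log^2q).
\end{equation}
The reduction is deterministic and runs in time $n^{O(t)}N^{O(1)}$. It remains to choose $q$.

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
By \eqref{eq:lb} and Bertrand's postulate, there is a prime $q=\Theta(\log\ell/\log\log\ell)$ for which $\lb\le\ell$. Since $q$ is a constant, the reduction runs in polynomial time. The gap is $\Theta(q/\log q)=\Theta(\log\ell/(\log\log\ell)^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
Choose a prime $q$ with $q^2\log q=\Theta(\log n)$. By \eqref{eq:size}, $\log N=\Theta(q^2\log^2q)=\Theta(\log n\log\log n)$. So the reduction takes time $n^{O(\log\log n)}$, and the gap is $\Theta(q/\log q)=\Theta(\sqrt{\log N}/(\log\log N)^2)$.

To make all lengths positive, replace each zero by $1/N$ before scaling, and then scale by $Nr^q$. A schedule for the new instance gives a schedule for the old one with the same start times, so Lemma~\ref{lem:no} still holds.

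For the other case, take the schedule of Lemma~\ref{lem:yes}. Sort its operations by start time, then by machine, and then with operations of length zero first. This order is consistent with the order of the operations in every job and on every machine. Delay the $i$th operation by $(i-1)/N$. Each operation is now delayed by at least $1/N$ more than those preceding it, so the schedule is feasible for the new lengths. Its makespan is at most $3S+1$.
\end{proof}

\section{Tightness of the gap}\label{sec:upper}

In an instance of Theorem~\ref{thm:lb}, a job has far more than $\lb$ operations of length zero. For completeness we show that the upper bound of Feige and Scheideler is not affected by such operations. We use their result for preemptive schedules~\cite{FS02}: every acyclic job shop with positive integer lengths has a preemptive schedule of length $O(\lb\log\log\lb)$. The conversion below is a variant of the flattening step of~\cite{SSW94}.

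\begin{lemma}\label{lem:flatten}
Suppose that a flow shop, after deleting its operations of length zero, has a preemptive schedule of length $P$. Then the original instance has a schedule of makespan at most $4P(1+\log\lb)$.
\end{lemma}
\begin{proof}
An operation has \emph{level} $i\ge0$ if its length is in $[2^i,2^{i+1})$. Its \emph{span} is the interval from the beginning to the end of its processing in the preemptive schedule. A \emph{slot} of level $i$ is an interval $[l2^{i-1},(l+1)2^{i-1}]\subseteq[0,P]$ with $l$ an integer. The span of an operation of level $i$ contains a nonempty run of consecutive slots of level $i$.

Fix a machine and a level $i$, and consider a run of $s$ slots. If all slots in the span of an operation belong to this run, then the span lies in the run extended by one slot on each side. There are at most $\lfloor(s+2)/2\rfloor\le s$ such operations, since each needs at least $2^i$ time on the machine. By Hall's theorem, we can give each operation a slot of its level inside its span, so that operations of the same level on the same machine get different slots.

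Sort the slots of all levels by their left endpoints. In this order, replace each slot of level $i$ by a phase of length $2^{i+1}$, in which the operations given to that slot are run without interruption. Successive operations of a job have spans with disjoint interiors, so they are run in the correct order and in different phases. No machine is in the middle of an operation at the boundary of a phase, so the operations of length zero can be performed there. The phases of each level have total length at most $4P$, and there are at most $1+\log\lb$ levels.
\end{proof}

It follows that the optimum of every flow shop is $O(\lb\log\lb\log\log\lb)$. Thus $\lb$ itself estimates the optimum to within $O(\log\lb\log\log\lb)$, and Theorem~\ref{thm:lb} is tight up to a factor of $O((\log\log\ell)^3)$.

\section{Conclusion}

We showed that the nearly logarithmic hardness known for generalized flow shops~\cite{MS11} holds even when every job must visit every machine, and that it follows from $P\ne NP$ alone. This determines the inapproximability of flow shop as a function of $\lb$, up to a power of $\log\log\lb$. In the earlier reduction, the instance specifies which jobs obstruct each other. In ours, all classes obstruct each other, and the difficulty is in making jobs of the same class arrive together.

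\paragraph{The right bound in terms of $N$?}
A station with gap roughly $q$ uses only $q$ operation lengths, which is why the bound in terms of $\lb$ is tight. But it uses about $q^2$ speeds, and its size is exponential in the number of speeds. This is the source of the square root in Theorem~\ref{thm:size}. A station of size $2^{q^{1+o(1)}}$ that satisfies Lemmas~\ref{lem:batch} and~\ref{lem:packing} would give hardness $(\log N)^{1-o(1)}$. We do not know whether such a station exists. Could the fixed machine order instead be exploited to approximate flow shop within $(\log N)^{1-\epsilon}$?

\end{document}
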